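\documentclass[a4paper,11pt,notitlepage]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\tr}{\mathop{\mathrm{Tr}}}
\newcommand{\dv}{\mathop{\mathrm{div}}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\renewcommand{\vec}[1]{\boldsymbol{#1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Fisher--Hartwig asymptotics, negative moments and multiplicative chaos for spectral determinants of random matrices with prescribed singular values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the spectral determinant $\det(z-AU)$, where $U$ is a Haar unitary matrix and $A$ is a bounded deterministic matrix whose singular values do not concentrate at one point. We find the large-$N$ asymptotics, constant included, of its joint absolute moments at any finite number of points in the bulk of the spectrum. The exponents are arbitrary real numbers greater than $-2$, and the points may approach one another on all mesoscopic scales. As a consequence, powers of the determinant converge to a Gaussian multiplicative chaos in the whole subcritical phase, and we obtain the leading order of its maximum. The covariance of the underlying field contains an explicit term which depends on the singular values. The proof combines Schur function expansions, a comparison with a Coulomb gas on thin annuli, and Ward identities along circles.
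\end{abstract}

\section{Introduction}
\label{s1}

Let $A$ be a fixed complex $N\times N$ matrix, let $U$ be drawn from the Haar measure on the unitary group $U(N)$, and let
\[
\chi(z)=\det(z-AU)=\prod_{j=1}^N(z-\lambda_j).
\]
The law of $\chi$ depends only on the singular values of $A$. Every bi-unitarily invariant ensemble, such as the Ginibre ensemble, a truncation of a random unitary matrix, or a product of those, has a spectrum which is a mixture of such laws. For positive integers $m$, Fyodorov and Khoruzhenko \cite{FK1,FK2} obtained the duality
\begin{equation}\label{FK}
\E|\chi(z)|^{2m}=\hbox{const.}\int_{\C^{m\times m}}
\frac{\det(|z|^2I+Z^*Z\otimes A^*A)}{\det(I_m+Z^*Z)^{N+2m}}\,(dZ),
\end{equation}
and in \cite{FK2} they traced it to the fermionic colour-flavour transformation of Zirnbauer \cite{Z}. The bosonic transformation gives a companion formula for negative integers $m$ when $|z|>\|A\|$. Inside the spectrum those negative moments diverge, and \cite{FK2} introduces a deformed transformation to treat a regularized version of them.

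In all these formulas the exponent is a matrix size, hence an integer. The exponents which describe a typical $\chi$ are not integers. The eigenvalue density and the fluctuations of $\log|\chi|$ are governed by $m$ near zero, the large values of $|\chi|$ by $0<m\le\sqrt2$, and the unregularized negative moments have $-1<m<0$. In this paper we determine the asymptotics in the bulk for all real $m>-1$, jointly at several points.

The limiting eigenvalue distribution of $AU$ is given by the single ring theorem \cite{FZ,HL,GKZ,RV}, which holds in the bulk down to the optimal scale \cite{BES}. There are also exact expressions for the mean and the joint eigenvalue densities \cite{WF,KK}. For non-integer moments, Webb and Wong \cite{WW} treated one point in the Ginibre ensemble, and Dea\~no, McLaughlin, Molag and Simm \cite{DMMS} one point for truncations, that is, when $A$ is a projection. The work closest to ours is that of Bourgade, Dubach, Hartung and Keles \cite{BDHK}. They proved the multi-point Fisher--Hartwig formula with non-negative exponents, and convergence to multiplicative chaos, for random normal matrices; see \cite{Sph} for the spherical ensemble. These results rest on the determinantal structure of the eigenvalues. For matrices with independent entries, convergence to chaos was obtained in \cite{CL,CFG}. For general $A$ neither structure is available, and we know of no earlier asymptotic formula for a non-integer moment in the bulk, even at one point.

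Our method borrows from \cite{BF,BDHK} the idea of cutting a logarithmic singularity into a local and a smooth part, and of treating the smooth part by Ward identities \cite{AHM}. For $AU$ we have such identities only in the angular variables. We therefore treat the moduli separately, by identifying them with the norms which appear in a Gram--Schmidt process.

Section \ref{s2} states and discusses the results. Sections \ref{s3} and \ref{s4} describe the moduli and give rough bounds on the moments. Sections \ref{s5}--\ref{s7} deal in turn with the radial, angular and local contributions, and Section \ref{s8} with multiplicative chaos. Two elementary calculations are placed in the Appendix.

\section{An overview of the results}
\label{s2}

Put $a=A^*A$, with eigenvalues $a_1,\ldots,a_N$, and write $\av{\cdot}=N^{-1}\tr$. Our only assumption on $A$ is that
\begin{equation}\label{hyp}
\|a\|\le K,\qquad \av{a^2}-\av{a}^2\ge 1/K
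\end{equation}
for a fixed constant $K>2$, which may be as large as we like. In particular $A$ may be singular. For $u>0$ define
\begin{equation}\label{tu}
t(u)=\av{(a+u)^{-1}}^{-1}-u,\qquad
\alpha(u)=\av{\frac{a}{a+u}}=\frac{t(u)}{t(u)+u}.
\end{equation}
The function $t$ increases from $\av{a^{-1}}^{-1}$ to $\av{a}$, which are the squared radii of the ring. For $z$ in the open ring let $u_z$ solve $t(u_z)=|z|^2$, and let
\[
\B_K=\{z:\ 1/K\le u_z\le K\}.
\]
This annulus is what we mean by the bulk. The potential and the density of the single ring law are
\[
\V(z)=\log|z|^2+\av{\log\frac{a+u_z}{|z|^2+u_z}},\qquad \rho=\frac{\Delta\V}{4\pi}.
\]
One more function enters the answer:
\begin{equation}\label{Lambda}
\Lambda(z,w)=\av{\frac{a}{a+u_z}}\av{\frac{a}{a+u_w}}\Big/\av{\frac{a}{(a+u_z)(a+u_w)}}.
\end{equation}
Below, $G$ is the Barnes function.

\begin{theorem}\label{T1}
Assume (\ref{hyp}). Let $m\le K$, let $z_1,\ldots,z_m\in\B_K$ be at mutual distances at least $N^{-1/2+1/K}$, and let $-1+1/K\le s_l\le K$. Then, as $N\to\infty$, uniformly in $A$, $z_l$ and $s_l$,
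\begin{align}\nonumber
\E\prod_{l=1}^m|\chi(z_l)|^{2s_l}=(1+o(1))
&\prod_{l=1}^m e^{Ns_l\V(z_l)}\,\frac{(2\pi)^{s_l/2}}{G(1+s_l)}\,
\big(\pi N\rho(z_l)\Lambda(z_l,z_l)\big)^{s_l^2/2}\\ \label{FH}
&\times\prod_{k<l}\left(\frac{\Lambda(z_k,z_l)}{|z_k-z_l|^2}\right)^{s_ks_l}.
\end{align}
\end{theorem}

The singular values are not required to converge. The right-hand side has a pole at $s_l=-1$, so the range of real exponents is the natural one.

Theorem \ref{T1} is a special case of a formula which also contains linear statistics. For a signed measure $\sigma$, which we call a charge, put
\begin{gather*}
\Psi(z)=\log|\chi(z)|^2-N\V(z),\qquad \Psi(\sigma)=\int\Psi\,d\sigma,\\
\En(\sigma,\tau)=-\iint_{z\ne w}\log|z-w|^2\,\sigma(dz)\tau(dw),\qquad \En(\sigma)=\En(\sigma,\sigma).
\end{gather*}
Fix a smooth radial probability density supported in the unit disc. Let $\varphi_{z,r}$ be its copy rescaled to the disc of centre $z$ and radius $r$, and let $\varphi_{z,0}$ be the unit atom at $z$. We call the charge
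\begin{equation}\label{adm}
\sigma=\sigma_{\rm sm}+\sum_{l=1}^m s_l\,\varphi_{z_l,r_l},\qquad m\le K,\quad |s_l|\le K,
\end{equation}
\emph{admissible} if all its terms are supported in $\B_K$ and the following hold. The density $\sigma_{\rm sm}$ is smooth, and it and its derivatives up to order four are bounded by $K$. Each $r_l$ is zero or at least $N^{-1/2+1/K}$. The atoms satisfy the conditions of Theorem \ref{T1}.

\begin{theorem}\label{T2}
Uniformly in $A$ satisfying (\ref{hyp}) and in admissible $\sigma$,
\begin{equation}\label{gen}
\log\E e^{\Psi(\sigma)}=\frac12\En(\sigma)+\frac12\iint\log\Lambda\,d\sigma d\sigma+\frac12\sigma(\C)
+\sum_{l:\,r_l=0}\Upsilon(s_l,z_l)+o(1),
\end{equation}
where
\[
\Upsilon(s,z)=\frac{s^2}{2}\log\big(\pi N\rho(z)\big)+\frac s2\log 2\pi-\frac s2-\log G(1+s).
\]
\end{theorem}

For $\sigma=\Delta f/4\pi$, with $f$ smooth and supported in the bulk, (\ref{gen}) says that $\sum_jf(\lambda_j)-N\int f\rho$ is asymptotically a centred Gaussian variable. Its variance is the familiar $\frac1{4\pi}\int|\nabla f|^2$ plus a correction, coming from $\Lambda$, which sees only the radial part of $f$.

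Now suppose that the eigenvalue distribution of $a$ converges weakly. Let $\mathcal R$ be the open ring and $\Lambda_\infty$ the function (\ref{Lambda}) of the limiting distribution. Let $\psi$ be the centred Gaussian field on $\mathcal R$ with covariance
\[
\mathcal C(z,w)=\log\frac{\Lambda_\infty(z,w)}{|z-w|^2};
\]
this kernel is positive semi-definite by (\ref{gen}). For $0<s<\sqrt2$ the measures $e^{s\psi(\varphi_{z,r})}d^2z/\E e^{s\psi(\varphi_{z,r})}$ converge as $r\to0$ to the Gaussian multiplicative chaos $M_s$, which almost surely charges every open set \cite{RhV,Ber}. The value $\sqrt2$ is critical.

\begin{theorem}\label{T3}
Assume (\ref{hyp}) and that the eigenvalue distribution of $a$ converges. For $0<s<\sqrt2$,
\[
\frac{|\chi(z)|^{2s}}{\E|\chi(z)|^{2s}}\,d^2z\ \longrightarrow\ M_s
\]
in law, for the vague topology on $\mathcal R$. For every closed disc $D\subset\mathcal R$,
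\[
\frac1{\log N}\max_{z\in D}\Big(\log|\chi(z)|-\frac N2\V(z)\Big)\ \longrightarrow\ \frac1{\sqrt2}\qquad\hbox{in probability.}
\]
\end{theorem}

The constant $1/\sqrt2$ was found for the Ginibre ensemble in \cite{Lam}.

Two examples serve as checks on (\ref{FH}); they are not used later. If $A$ is a projection of rank $\mu N$, then $\pi\rho=(1-\mu)/(1-|z|^2)^2$ and $\Lambda=\mu$. This is the squared capacity of the limiting disc, which occupies the same place in the formula of \cite{BDHK}. If $a$ follows the Marchenko--Pastur law of a square matrix, then $\pi\rho=1$ and
\[
\Lambda(z,w)=1-(1-|z|^2)(1-|w|^2).
\]
Here $-\log\Lambda$ is the limiting covariance of $\log\det(a+u_z)$ and $\log\det(a+u_w)$ for a Wishart matrix. So $\Lambda$ is cancelled when the singular values are allowed to fluctuate as in the Ginibre ensemble. With the singular values frozen, the answer differs from that of the Coulomb gas with the same density.

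\medskip

We use the following conventions. Positive constants $C,c$ depend only on $K$ and other fixed parameters. An event is \emph{negligible} if its probability is $O(N^{-D})$ for every $D$, uniformly in all data. We write $Y=O_\prec(b)$ if $\{|Y|>N^\eta b\}$ is negligible for each $\eta>0$. Derivatives of order $k$ are denoted by $\partial^k$. We fix $\varepsilon>0$, sufficiently small in terms of $K$, and three lengths
\[
\delta=N^{-\varepsilon^2},\qquad \delta_0=N^{-1/2+\varepsilon},\qquad \delta_1=N^{-1/2+\varepsilon/2}.
\]
Until the end of Section \ref{s7} the matrix $A$ is invertible, but no constant depends on $\|A^{-1}\|$.

Since $t'=\av{(a+u)^{-2}}/\av{(a+u)^{-1}}^2-1$, assumption (\ref{hyp}) implies that on any fixed compact range of $u$ the functions $t$, $t'$, $\alpha$, $1-\alpha$ and $-\alpha'$ lie between $c$ and $C$ and have bounded derivatives. In particular, if $K'<K''$ are fixed, $\B_{K''}$ contains a $c$-neighbourhood of $\B_{K'}$.

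\section{Eigenvalue moduli and the Gram--Schmidt process}
\label{s3}

Let $\D(\lambda)=\prod_{i<j}(\lambda_i-\lambda_j)$ and $\lambda_j=\sqrt{y_j}e^{i\phi_j}$. We call a law of $N$ points \emph{radial} if it has the form
\begin{equation}\label{rad}
\frac1{N!}\,|\D(\lambda)|^2\,F(dy)\prod_j\frac{d\phi_j}{2\pi}
\end{equation}
with a symmetric measure $F$ on $(0,\infty)^N$. Integrating out the angles, as Kostlan did \cite{Ko}, shows that the squared moduli are distributed, up to order, as the coordinates of a vector with law
\begin{equation}\label{lab}
\prod_j y_j^{N-j}\,F(dy).
\end{equation}
From now on $y_j$ denote these \emph{labelled} coordinates. Put $x_j=\log y_j$ and $\Theta_n=x_1+\cdots+x_n$.

Radial laws have two properties which we shall need. First, exchanging two coordinates in (\ref{lab}) gives
\begin{equation}\label{exch}
\Prob(x_j\ge x_i+r)\le e^{-(j-i)r},\qquad i<j,\quad r>0.
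\end{equation}
Second, let $\mathcal A$ be a rotation-invariant set and $\Phi\ge0$ a function of the points lying in $\mathcal A$. Let $I=\{j:\sqrt{y_j}\in\mathcal A\}$. Define $\widehat\Phi(y)$ as the average of $\Phi$ over the angles $(\phi_i)_{i\in I}$ with density proportional to $|\det(\lambda_i^{N-j})_{i,j\in I}|^2$. It depends only on $I$ and $(y_j)_{j\in I}$, and not on $F$. For every symmetric function $H\ge0$ of the moduli,
\begin{equation}\label{loc}
\E[\Phi H]=\E[\widehat\Phi H].
\end{equation}
To see this, apply the Laplace expansion to $\D$ along the points in $\mathcal A$ and integrate over the remaining angles. Different complementary minors are orthogonal, so only squares of minors survive. The angular integral of each square is a permanent in the $y_j$. Expanding the permanents and using the symmetry of $F$ gives (\ref{loc}).

\medskip

The eigenvalues of $AU$ have a radial law, and \emph{the variables $e^{\Theta_n}$ are jointly distributed as the leading principal minors of $U^*aU$}. This is a form of the relation of Kieburg and K\"osters \cite{KK}; the same minors govern long products in \cite{Re}. Here is a short derivation. Let $X$ have a bi-unitarily invariant density $f$. Let $F(y)$ be the integral of $f(T)$ over the off-diagonal entries of an upper triangular matrix $T$ with $|T_{jj}|^2=y_j$. By the Schur decomposition, the randomly ordered eigenvalues have density proportional to $|\D|^2F$, so $F$ is symmetric. By the QR decomposition, the squared diagonal entries of the triangular factor have density proportional to $\prod y_j^{N-j}F$. They are the ratios of consecutive leading minors of $X^*X$. Now let $X$ tend in law to $U'AU$, with $U'$ an independent Haar matrix.

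If $\kappa$ is a partition, $\prod y_j^{\kappa_j}$ is therefore the highest-weight matrix element of $U^*aU$ in the representation $\kappa$. Writing $S_\kappa$ for the Schur function \cite{Mac}, Schur's lemma gives
\begin{equation}\label{schur}
\E\prod_jy_j^{\kappa_j}=\frac{S_\kappa(a)}{S_\kappa(I_N)},\qquad\hbox{in particular}\qquad
\E e^{\Theta_n}=\hat e_n:=\frac{e_n(a)}{\binom Nn},
\end{equation}
where $e_n$ is the elementary symmetric function.

\medskip

Our second radial law is a Coulomb gas. Write $\V(z)=V(x)$ with $x=\log|z|^2$. By (\ref{tu}), the expression defining $\V$ is stationary in $u$, so $V'=1-\alpha$. Keep $V$ on the interval corresponding to $\B_{16K}$ and extend it to the real line with $c\le V''\le C$ and $V'''$ bounded. \emph{The gas} is the law (\ref{rad}) with $F(dy)\propto\prod_je^{-NV(\log y_j)}dy_j$. We denote it by $\Prob_0$, $\E_0$. It is a determinantal process. From now on $\rho$ is its equilibrium density, equal to $V''/\pi|z|^2$ where $0\le V'\le1$ and to zero elsewhere. In the bulk this agrees with Section \ref{s2}. Put
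\[
\bar\Theta_n=\min_x\big(NV(x)-(N-n)x\big),\qquad \bar x_n=\bar\Theta_n-\bar\Theta_{n-1},\qquad \beta_n=NV''(\bar x_n).
\]
Then $V'(\bar x_n)=1-n/N+O(1/N)$ and $\bar x_n-\bar x_{n+1}=1/\beta_n+O(N^{-2})$. For $x$ in the bulk,
\begin{equation}\label{leg}
\max_n\big(\bar\Theta_n+(N-n)x\big)=NV(x)+O(1/N).
\end{equation}
In the gas the $x_n$ are independent, with densities $p^0_n\propto e^{(N-n+1)x-NV(x)}$. By Laplace's method they have means $\bar x_n+O(1/N)$ and Gaussian tails on the scale $N^{-1/2}$. For fixed $0<\eta<1/6$ and $x=\bar x_n+O(N^{-1/2+\eta})$,
\begin{equation}\label{gauss}
p_n^0(x)=\sqrt{\beta_n/2\pi}\;e^{-\beta_n(x-\bar x_n)^2/2}\,\big(1+O(N^{-1/2+3\eta})\big).
\end{equation}

We call $n$ a \emph{bulk label} if $n/N=\alpha(u)$ with $1/(8K)\le u\le 8K$. For such $n$, and $|z|^2=t(u)$,
\begin{gather}\label{ratio}
\frac{e_{n+1}}{e_n}=u+O(1/N),\qquad q_n:=\frac{\hat e_{n+1}}{\hat e_n}=t(u)+O(1/N),\\ \label{en}
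\log\hat e_n=\bar\Theta_n+\frac12\log\frac{\Lambda(z,z)}{|z|^2}+o(1).
\end{gather}
Indeed, for any $v>0$ the number $e_nv^{N-n}/\det(a+v)$ is the probability of $n$ successes in independent trials with probabilities $a_i/(a_i+v)$. For $v=e_{n+1}/e_n$ the value $n$ is a mode. A mode lies within $1$ of the mean $N\alpha(v)$ \cite{Da}, which gives (\ref{ratio}). For (\ref{en}) take $v=u$, and apply the local limit theorem to these trials and to $N$ trials with common probability $\alpha(u)$. The ratio of the second variance to the first is $\Lambda(z,z)/|z|^2$.

\medskip

We realize $U$ by the Gram--Schmidt process applied to independent standard complex Gaussian vectors $\vec g_1,\ldots,\vec g_N$. Then $x_n$ is a function of $\vec g_1,\ldots,\vec g_n$.

\begin{lemma}\label{L1}
Let $n$ be a bulk label.

(i) For fixed real $s$, fixed $p\ge2$ and any set of labels $J$,
\[
\E e^{s(\Theta_n-\bar\Theta_n)}\le C,\qquad
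\big\|\Theta_n-\E[\Theta_n\mid \vec g_j,\ j\notin J]\big\|_p\le C\sqrt{|J|/N}.
\]

(ii) We have $\|x_n-\bar x_n\|_p\le CN^{-1/2}$. Fix $0<\eta<1/6$. Outside a negligible set of $(\vec g_1,\ldots,\vec g_{n-1})$, the conditional density $p_n$ of $x_n$ satisfies (\ref{gauss}), and the event $|x_n-\bar x_n|>N^{-1/2+\eta}$ is conditionally negligible.
\end{lemma}

\begin{proof}
For a set of labels $I$ let $\Gamma$ be the matrix with columns $\vec g_i$, $i\in I$. Put
\[
\Theta_I=\log\frac{\det\Gamma^*a\Gamma}{\det\Gamma^*\Gamma},\qquad B_I=a-a\Gamma(\Gamma^*a\Gamma)^{-1}\Gamma^*a .
\]
The matrix $B=B_I$ vanishes on the span of these columns, $0\le B\le a$, and $a-B$ has rank $|I|$. For $j\notin I$ let $\vec w$ be the normalized projection of $\vec g_j$ on the orthogonal complement of the span. Schur complements give
\begin{equation}\label{step}
\Theta_{I\cup\{j\}}-\Theta_I=\log\vec w^*B\vec w,\qquad
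B_{I\cup\{j\}}=B-\frac{B\vec w\vec w^*B}{\vec w^*B\vec w}.
\end{equation}
Given all vectors except $\vec g_j$, the vector $\vec w$ is uniform on the unit sphere of a space of dimension $N-|I|$.

The fraction of the $a_i$ exceeding $c$ is at least $\alpha(u/2)-2c/u$. For small $c$ this is at least $n/N+c$. By interlacing, $B_I$ has at least $cN$ eigenvalues above $c$ whenever $|I|\le n$. So $\vec w^*B\vec w$ has bounded negative moments of every fixed order. By Bernstein's inequality, each form $\vec w^*B^k\vec w$, $k\le3$, has Gaussian tails on the scale $N^{-1/2}$.

Take $I=\{1,\ldots,n\}\setminus\{j\}$ in (\ref{step}). Write $B_n=B_{\{1,\ldots,n\}}$ and let $\E_j$ be the average over $\vec g_j$. We find
\[
\E_j|Y-\E_jY|^p\le CN^{-p/2}\quad\hbox{for }Y=\Theta_n,\ \tr B_n,\ \tr B_n^2,
\]
and $\E_je^{s(\Theta_n-\E_j\Theta_n)}\le1+C/N$. When the vectors are revealed one at a time, the martingale differences of $Y$ are conditional expectations of $Y-\E_jY$. Burkholder's inequality gives the second bound in (i), and also $\|Y-\E Y\|_p\le C$. Jensen's inequality gives $\E e^{s(\Theta_n-\E\Theta_n)}\le C$. Then $\E\Theta_n=\bar\Theta_n+O(1)$ by (\ref{en}), which completes (i).

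Let $\mu_n$ and $v_n$ be the mean and variance of the $k=N-n$ non-zero eigenvalues of $B_n$. Both fluctuate by $O(1/N)$ in every $L^p$. Formula (\ref{schur}), applied conditionally to $B_n$, gives
\[
\E\big[e^{\Theta_n}\mu_n\big]=\hat e_{n+1},\qquad
\E\Big[e^{\Theta_n}\Big(\mu_n^2-\frac{v_n}{k-1}\Big)\Big]=\hat e_{n+2}.
\]
As $e^{\Theta_n}/\hat e_n$ is bounded in $L^2$, it follows that
\[
\E\mu_n=q_n+O(1/N),\qquad \frac{\E v_n}{k}=q_n(q_n-q_{n+1})+O(N^{-2}).
\]
By (\ref{step}), $\E v_n/k$ changes by $O(N^{-2})$ when $n$ increases by one. Average the last identity over $\lfloor\sqrt N\rfloor$ consecutive labels and use (\ref{ratio}). We obtain
\[
\mu_n=e^{\bar x_{n+1}}+O_\prec(1/N),\qquad
\frac{v_n}k=\frac{e^{2\bar x_{n+1}}}{\beta_{n+1}}\big(1+O_\prec(N^{-1/2})\big).
\]
The same estimates hold with $n-1$ in place of $n$. The tail and moment bounds in (ii) follow from (\ref{step}) and Bernstein's inequality. The estimate of $p_n$ follows from the local limit formula (\ref{llt}) of the Appendix, on substituting $y=e^x$.
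\end{proof}

Compare $x_j$, by means of (\ref{exch}), with the bulk labels nearest to $N\alpha(5K)$ and $N\alpha(1/(5K))$. This gives the following in both ensembles.
\begin{equation}\label{edge}
\parbox{0.85\textwidth}{Off a negligible event, $\sqrt{y_j}$ lies beyond the outer circle of $\B_{4K}$ for all $j\le N\alpha(7K)$, and within its inner circle for all $j\ge N\alpha(1/(7K))$.}
\end{equation}

\section{Positive and negative moments up to a power of $N$}
\label{s4}

In this section $\E$ refers to either ensemble. We write $\Psi=\log|\chi|^2-N\U$, where $\U=\V$ for the matrix and $\U(z)=\int\log|z-w|^2\rho(w)\,d^2w$ for the gas. In the bulk the latter equals $\V-\bar\Theta_0/N$. So for a charge of total mass zero, $\Psi(\sigma)$ is the same function of the points in both ensembles.

\begin{lemma}\label{L2}
Fix $M>1$. Let $\sigma$ be a charge in $\B_{4K}$ of total variation at most $M$. Suppose it consists of a density bounded by $N^M$ and at most $M$ atoms, with weights at least $-1+1/M$ and mutual distances at least $1/N$. Then
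\[
N^{-C}\le\E e^{\Psi(\sigma)}\le N^C.
\]
\end{lemma}

\begin{proof}
\emph{Positive moments.} Let $m$ be a fixed positive integer and $z\in\B_{5K}$. The dual Cauchy identity and orthogonality in the angles in (\ref{rad}) give
\[
\E|\chi(z)|^{2m}=\sum_{m\ge\kappa_1\ge\cdots\ge\kappa_N\ge0}S_{\kappa'}(I_m)^2\;\E\prod_jy_j^{\kappa_j}|z|^{2(m-\kappa_j)}.
\]
For the matrix this is the expansion behind (\ref{FK}), see \cite{FK2}. The number of terms and the coefficients are at most $N^C$.

Let $n_1,\ldots,n_m$ be the column lengths of $\kappa$. Pieri's rule gives $S_\kappa(a)\le\prod e_{n_l}(a)$, and the dimension formula gives $S_\kappa(I_N)\ge N^{-C}\prod\binom N{n_l}$. The sequence $|z|^{2(N-n)}\hat e_n$ is log-concave by Newton's inequalities. By (\ref{leg}), (\ref{ratio}) and (\ref{en}), it is therefore at most $Ce^{N\V(z)}$ for all $n$. In the gas $\E_0\prod y_j^{\kappa_j}\le C\exp\sum\kappa_j\bar x_j$, and $\sum_j\max(\bar x_j,\log|z|^2)=N\U(z)+O(1)$ by (\ref{leg}). In both cases
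\begin{equation}\label{pos}
\E e^{m\Psi(z)}\le N^C.
\end{equation}

\emph{Negative moments.} Let $z_1,\ldots,z_m\in\B_{4K}$ be distinct, and put $Z=\prod_le^{-\Psi(z_l)/2}$. We claim that for fixed $0<\gamma<2$
\begin{equation}\label{neg}
\E Z^\gamma\le N^C|\D(z_1,\ldots,z_m)|^{-2}.
\end{equation}
Fix $\theta\in(\gamma,2)$ and put $n_l=\lfloor N\alpha(u_{z_l})\rfloor$. The polynomial $\D(z)\prod z_l^{N-n_l}$ has degree less than $N$ in each variable. Lagrange interpolation at the points $\lambda_j$, in each variable, yields
\[
|\D(z)|\,Z\le\sum_I\frac{W_I}{\prod_l|z_l-\lambda_{i_l}|},\qquad
W_I=\frac{|\D(\lambda_{I^c})|}{|\D(\lambda)|}\prod_l\Big|\frac{\lambda_{i_l}}{z_l}\Big|^{N-n_l}e^{N\U(z_l)/2},
\]
where $I=(i_1,\ldots,i_m)$ runs over tuples of distinct indices. Put
\[
Y=\sum_IW_I^2\prod_l|z_l-\lambda_{i_l}|^{-\theta}.
\]
In the mean of $Y$ the factor $|\D(\lambda)|^2$ of (\ref{rad}) cancels. Hence
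\begin{equation}\label{EY}
\E Y=\E\prod_{l=1}^m y_l^{\,l-n_l}\,\omega_l(y_l)\,|z_l|^{-2(N-n_l)}e^{N\U(z_l)},
\end{equation}
where $\omega_l(y)$ is the mean of $|\lambda-z_l|^{-\theta}$ over the circle $|\lambda|^2=y$. The function $\omega_l$ is locally integrable, and bounded away from the point $y=|z_l|^2$.

We show that $\E Y\le N^C$. In the gas the factors are independent. The normalizing constant of $p_l^0$ is $e^{-\bar\Theta_0+O(\log N)}$, and the concave function $(N-n_l+1)x-NV(x)$ is within $O(1)$ of its maximum at $x=\log|z_l|^2$. So each factor has mean at most $N^C$.

For the matrix, condition on $\vec g_1,\ldots,\vec g_{l-1}$. Put $k=N-l+1$, $n=n_l-l$, $u=u_{z_l}$, $t=|z_l|^2$ and $\alpha=\alpha(u)$. Writing a Gaussian vector as its length times its direction gives
\[
\E_l\,y_l^{-n}=\frac{(k-1)!}{(n-1)!\,(k-n-1)!}\int_0^\infty\frac{v^{n-1}\,dv}{\det(1+vB_{l-1})}.
\]
The prefactor is at most $N^C(t+u)^Nt^{-\alpha N}u^{-(1-\alpha)N}$. By interlacing, the determinant is at least $\det(1+va)/(1+Kv)^m$. The function $v^{\alpha N}/\det(1+va)$ is log-concave in $\log v$ and maximal at $v=1/u$. For $|\log uv|\ge1$ it is smaller than its maximum by a factor $e^{-cN|\log uv|}$. Therefore
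\[
\E_l\,y_l^{-n}\le N^Ct^{N-n_l}e^{-N\V(z_l)}.
\]
To insert $\omega_l$, let $p$ be the conditional density of $y_l$. It is proportional to the volume of a section of a simplex. By Brunn's theorem $p^{1/(k-2)}$ is concave on its support, which has length at least $c$ by (\ref{hyp}) and interlacing. So each $y_0\ge t/2$ in the support adjoins an interval of length $c/N$ on which $y^{-n}p(y)\ge c\,y_0^{-n}p(y_0)$. It follows that $y_0^{-n}p(y_0)\le CN\,\E_ly_l^{-n}$, and inserting $\omega_l$ costs a factor $CN$. Integrating (\ref{EY}) in the order $l=m,\ldots,1$ gives $\E Y\le N^C$.

Now let $\Xi_l=e^{-N\U(z_l)/2}\max_{|w-z_l|\le2/N}|\chi(w)|$. By subharmonicity and (\ref{pos}), each of its moments is at most $N^C$. Let $d_l$ be the distance from $z_l$ to the nearest $\lambda_j$. Then $e^{\Psi(z_l)/2}\le Nd_l\,\Xi_l$: this is trivial for $d_l\ge1/N$, and otherwise follows from Cauchy's estimate for $\chi'$. The Cauchy--Schwarz inequality now gives
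\[
|\D(z)|^2Z^2\le N^mY\prod_ld_l^{\theta-2}\le N^CY\Big(Z\prod_l\Xi_l\Big)^{2-\theta}.
\]
Divide by $Z^{2-\theta}$, raise to the power $\gamma/\theta<1$ and apply H\"older's inequality. This proves (\ref{neg}).

\emph{General charges.} By H\"older's inequality we may treat separately the negative atoms, multiplied by a number slightly above $1$, and large multiples of the positive part and of the negative density. For the atoms, bound each factor by $1+e^{-\gamma\Psi(z_l)/2}$ with $\gamma$ close to $2$ and use (\ref{neg}). For the positive part use Jensen's inequality and (\ref{pos}). After adding the same bounded density to the positive and negative parts, the remaining term is $e^{-m\Psi(\nu)/2}$, where $m$ is a bounded integer and $\nu$ is a probability density bounded by $N^C$. By Jensen's inequality,
\[
e^{-m\Psi(\nu)/2}\le\exp\Big(-\int\log|\D|^2\,d\nu^{\otimes m}\Big)\int Z\,|\D|^2\,d\nu^{\otimes m}.
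\]
The first factor is at most $N^C$, and (\ref{neg}) bounds the mean of the second. Finally, (\ref{pos}) and (\ref{neg}) give $\E|\Psi(z)|\le C\log N$, and the lower bound follows from Jensen's inequality.
\end{proof}

The lemma applies also to $p\sigma$ for some $p>1$. Hence \emph{negligible events remain negligible after weighting by $e^{\Psi(\sigma)}$}.

We also record its consequences for the centred empirical measure $\X=\sum_j\delta_{\lambda_j}-N\rho$. Let $\Psi^*$ be $1$ plus the largest average of $|\Psi|$ over those squares of a grid of mesh $N^{-1/2}$ which meet $\B_{3K}$. Then $\E e^{\Psi^*/2}\le N^C$, so $\Psi^*=O_\prec(1)$. If $h$ is smooth, harmonic outside $\B_{3K}$ and vanishes at infinity, then
\begin{equation}\label{green}
\X(h)=\frac1{4\pi}\int\Psi\,\Delta h\;d^2z.
\end{equation}
If $h$ is supported in $\B_{3K}$ and $|\partial^kh(w)|\le|w-z|^{-k}$ for $k=0,1,2$ and some $z$ at distance at least $c$ from the complement of $\B_{3K}$, then
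\begin{equation}\label{sing}
|\X(h)|\le C\,\Psi^*\log N.
\end{equation}
Indeed, let $0\le h_0\le1$ be a smooth cut-off at scale $N^{-1/2}$ around $z$. Apply (\ref{green}) to $h(1-h_0)$. For the rest use $|\X(hh_0)|\le\X(h_0)+2N\int h_0\rho\le C\Psi^*$.

\section{Radial charges and thin annuli}
\label{s5}

Put $\varrho_n=e^{\bar x_n/2}$ and $c_{nn'}=\log\big(\Lambda(\varrho_n,\varrho_{n'})/\max(\varrho_n,\varrho_{n'})^2\big)$.

\begin{lemma}\label{L3}
Let $L=\sum_nw_n(\Theta_n-\bar\Theta_n)$ be a sum over bulk labels with $\sum|w_n|\le C$. Then, for the matrix,
\[
\log\E e^L=\frac12\sum_{n,n'}w_nw_{n'}c_{nn'}+o(1).
\]
\end{lemma}

\begin{proof}
We saw that $a$ has at least $n+cN$ eigenvalues above $c$. By the standard bounds on the extreme singular values of rectangular Gaussian matrices, the leading $n\times n$ block of $U^*aU$ is bounded below by a constant off a negligible event. There $\Theta_n=\tr h(P_nU^*aUP_n)$, where $P_n$ is the coordinate projection and $h$ is a fixed smooth function. The Poincar\'e inequality on $U(N)$ has constant $C/N$ \cite{MM}. It gives
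\[
\mathrm{Var}\,\tr h(P_nU^*aUP_n)\le C\|h'\|_\infty^2,\qquad
\mathrm{Var}(\Theta_n-\Theta_{n'})\le C|n-n'|/N+o(1).
\]
For the second bound we used that $h'$ acts on Hermitian matrices as a Lipschitz map for the Hilbert--Schmidt norm.

It suffices to argue along subsequences on which the distribution of $a$ converges. Take finitely many labels with convergent ratios $n/N$. For traces of polynomials in a Haar unitary matrix and bounded deterministic matrices, all joint cumulants of order at least three tend to zero \cite{MSS}. The first variance bound lets us approximate $h$ by polynomials. So every limit point of the vector $(\Theta_n-\bar\Theta_n)$ is Gaussian. Exponential moments converge as well, by Lemma \ref{L1}(i).

Let $n/N=\alpha(u)$ and $n'/N=\alpha(v)$, with $v-u$ bounded below. For two columns, $S_\kappa=e_ne_{n'}-e_{n+1}e_{n'-1}$. By (\ref{schur}) and (\ref{ratio}),
\[
\frac{\E e^{\Theta_n+\Theta_{n'}}}{\hat e_n\hat e_{n'}}
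=\frac{t(u)(v-u)}{v\,t(u)-u\,t(v)}+o(1)=e^{c_{nn'}}+o(1).
\]
The last equality follows from (\ref{tu}) and $\alpha(u)-\alpha(v)=(v-u)\av{a(a+u)^{-1}(a+v)^{-1}}$. This identifies the limiting covariance off the diagonal. The second variance bound extends it to the diagonal, and then (\ref{en}) shows that the limiting means vanish. The same bound lets us approximate $L$ in $L^2$ by a sum over finitely many labels. Since $e^L$ has bounded moments of all orders, the lemma follows.
\end{proof}

The next lemma says that on thin annuli the matrix looks like the gas, and that what happens there is nearly independent of radial statistics.

\begin{lemma}\label{L4}
Let $\bar\sigma$ be a radial charge in $\B_{2K}$ with total variation $O(1)$, whose density is $O(\delta^{-1})$ with gradient $O(\delta^{-2})$. Let $\mathcal A\subset\B_{3K}$ be a union of $O(1)$ annuli centred at the origin, of width $O(\delta)$. Let $\Phi\ge0$ be a function of the points in $\mathcal A$ with $\E\Phi^p+\E_0\Phi^p\le N^C$ for some fixed $p>1$. Then, for every $D$,
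\[
\E\big[\Phi\,e^{\Psi(\bar\sigma)}\big]=
\exp\Big(\frac12\En(\bar\sigma)+\frac12\iint\log\Lambda\,d\bar\sigma d\bar\sigma+\frac12\bar\sigma(\C)+o(1)\Big)\,\E_0\Phi+O(N^{-D}).
\]
\end{lemma}

\begin{proof}
Let $f(x)=\int\max(x,\log|z|^2)\,\bar\sigma(dz)$, so that $\Psi(\bar\sigma)=\sum_jf(x_j)-N\int\V d\bar\sigma$. Let $n_1$ and $n_2$ be the first and last bulk labels. By (\ref{edge}), off a negligible event,
\[
\sum_jf(x_j)=\bar\sigma(\C)\Theta_{n_1}+\sum_{n_1<j\le n_2}f(x_j)+(N-n_2)f(-\infty).
\]
Expand around $\bar\Theta_{n_1}$ and $\bar x_j$. The term of order zero is $N\int\V d\bar\sigma+O(1/N)$, by (\ref{leg}). After summation by parts, the linear term is the variable $L$ of Lemma \ref{L3} with
\[
w_n=f'(\bar x_n)-f'(\bar x_{n+1})=\bar\sigma\{\varrho_{n+1}<|z|\le\varrho_n\}.
\]
By Lemma \ref{L1}(ii) and Burkholder's inequality, the quadratic term is
\[
\frac12\sum_jf''(\bar x_j)/\beta_j+O_\prec(\delta^{-1}N^{-1/2}).
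\]
This is a Riemann sum for $\frac12\int f''=\frac12\bar\sigma(\C)$. The remainder is $O_\prec(\delta^{-2}N^{-1/2})$.

Let $J$ be the set of labels $j$ for which $\varrho_j$ is within $\delta$ of $\mathcal A$. Then $|J|\le C\delta N$. Put $L'=\E[L\mid\vec g_j,\ j\notin J]$. By Lemma \ref{L1}(i), $L-L'=O_\prec(\sqrt\delta)$. Altogether,
\begin{equation}\label{radexp}
\Psi(\bar\sigma)=\tfrac12\bar\sigma(\C)+L'+O_\prec(N^{-c}).
\end{equation}
All moments of $e^L$ and $e^{L'}$ are bounded, so $\E e^{L'}=(1+o(1))\E e^L$. For a radial charge $\En(\bar\sigma)=-\iint\log\max(|z|,|w|)^2d\bar\sigma d\bar\sigma$. Lemma \ref{L3} thus identifies $e^{\bar\sigma(\C)/2}\E e^{L'}$ with the exponential in the statement.

By H\"older's inequality and Lemma \ref{L2}, we may truncate $\Phi$ at a large power of $N$ at the cost of $O(N^{-D})$. By (\ref{loc}) we may then replace $\Phi$ by $\widehat\Phi$. In either ensemble, off a negligible event, only labels from $J$ fall in $\mathcal A$. So we may regard $\widehat\Phi$ as one and the same function of $(x_j)_{j\in J}$ in both. In view of (\ref{radexp}), it remains to show that
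\begin{equation}\label{fact}
\E\big[\widehat\Phi\,e^{L'}\big]=(1+o(1))\,\E e^{L'}\;\E_0\widehat\Phi+O(N^{-D}).
\end{equation}

Take $\eta=\varepsilon^2/12$. Let $\tilde p_j$ be $p^0_j$ conditioned on $|x-\bar x_j|\le N^{-1/2+\eta}$. Put $\mathcal L_j=\tilde p_j(x_j)/p_j(x_j)$ if $(\vec g_1,\ldots,\vec g_{j-1})$ is outside the exceptional set of Lemma \ref{L1}(ii), and $\mathcal L_j=1$ otherwise. Reveal first all vectors with labels outside $J$, and then those in $J$ in increasing order. The conditional density of $x_j$ is still $p_j$, since $x_j$ does not depend on later vectors. So the partial products of $\mathcal L=\prod_{j\in J}\mathcal L_j$ form a martingale of mean one.

By Lemma \ref{L1}(ii), the conditional $L^q$ norms of $\mathcal L_j-1$ are $O(N^{-1/2+3\eta})$ for each fixed $q\ge2$. Hence
\[
\E\mathcal L^q\le(1+CN^{-1+6\eta})^{|J|}\le C,\qquad
\|\mathcal L-1\|_q\le CN^{3\eta}\sqrt\delta=C\delta^{1/4},
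\]
the second bound by Burkholder's inequality. We may therefore insert $\mathcal L$ on the left of (\ref{fact}), and negligible events stay negligible under $\mathcal L\,d\Prob$. Under this measure the vectors outside $J$ keep their law. Until an exceptional set is met, the $x_j$ with $j\in J$ are drawn from $\tilde p_j$, independently of each other and of those vectors. This gives (\ref{fact}).
\end{proof}

With $\bar\sigma=0$ and $\Phi$ an indicator, the lemma shows that \emph{an event determined by the points in $\mathcal A$ which is negligible for the gas is negligible for the matrix}.

\section{Ward identities along circles}
\label{s6}

Let $z_l$ be the centres in (\ref{adm}), and put
\[
d(z)=\min\big(\delta,\ \delta_1+\min_l|z-z_l|\big).
\]
This function is $1$-Lipschitz, and its integral $\int_{\B_{4K}}d^{-2}$ is $O(\delta^{-2})$. Write $f_\sigma(\lambda)=\int\log|\lambda-z|^2\sigma(dz)$ for the potential of a charge.

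\begin{lemma}\label{L5}
Let $\sigma$ satisfy the conditions of Lemma \ref{L2}, with atoms only among the $z_l$, and with a density whose derivatives of order $k\le3$ are $O(\delta^{-1}d^{-2-k})$. Let $\vec b$ be a smooth vector field supported in $\B_{2K}$, with
\[
|\partial^k\vec b|\le C\delta^{-1}(\delta_0+d)^{-1-k},\qquad k\le4,
\]
such that $\tau=\dv\vec b$ has total variation $O(1)$. Then
\begin{equation}\label{glue}
\log\E e^{\Psi(\sigma+\tau)}-\tfrac12\En(\sigma+\tau)
=\log\E e^{\Psi(\sigma)}-\tfrac12\En(\sigma)+\E_0\Psi(\tau)+o(1)
\end{equation}
holds for the gas. It holds for the matrix too if $\vec b$ is tangent to the circles centred at the origin.
\end{lemma}

\begin{proof}
First multiply $\vec b$ by a smooth cut-off which vanishes within $\delta_1/2$ of the points $z_l$ and equals $1$ beyond distance $\delta_1$. This changes $\tau$ by a density $O(\delta^{-1}\delta_0^{-1}\delta_1^{-1})$ on discs of radius $\delta_1$, whose total variation is $O(\delta^{-1}N^{-\varepsilon/2})$. So $\Psi(\tau)$ changes by $O(N^{-c}\Psi^*)$ and the energies by $O(N^{-c}\log N)$. By Lemma \ref{L2}, every term of (\ref{glue}) changes by $o(1)$.

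After this modification the field $\xi=\vec b/\rho$ satisfies $|\partial^k\xi|\le C\delta^{-1}d^{-1-k}$. Let $\sigma'=\sigma+r\tau$ with $0\le r\le1$, and let $\E'$ be the expectation weighted by $e^{\Psi(\sigma')}$ and normalized. We shall prove that
\begin{equation}\label{mean}
\E'\Psi(\tau)=\En(\sigma',\tau)+c_N+o(1),
\end{equation}
where $c_N$ depends on $\vec b$, but neither on $\sigma'$ nor on the ensemble. The case $\sigma'=0$ of the gas shows that $c_N=\E_0\Psi(\tau)+o(1)$. Integration in $r$ then gives (\ref{glue}).

Regard $\xi$ as complex-valued and set
\[
Q(z,w)=\mathop{\mathrm{Re}}\frac{\xi(z)-\xi(w)}{z-w},\qquad Q(z,z)=0.
\]
Integration by parts gives the Ward identity
\[
\E'\Big[\sum_{i,j}Q(\lambda_i,\lambda_j)+\sum_j\big(\dv\xi+\xi\cdot\nabla f_{\sigma'}-N\xi\cdot\nabla\V\big)(\lambda_j)\Big]=0.
\]
If $\xi$ is tangent to circles, then $\xi\cdot\nabla\V=0$ and only the angles in (\ref{rad}) are differentiated. The identity then holds for every radial law. Next,
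\[
2\int Q(z,w)\rho(w)\,d^2w=\xi\cdot\nabla\V(z)-f_\tau(z),\qquad
\int\vec b\cdot\nabla f_{\sigma'}\,d^2z=\En(\sigma',\tau).
\]
Since $\X(f_\tau)=\Psi(\tau)$, the Ward identity becomes
\begin{equation}\label{ward}
\E'\Psi(\tau)=\En(\sigma',\tau)+c_N'+\frac1N\,\E'\Big[\iint Q\,d\X d\X+\X\big(\dv\xi+\xi\cdot\nabla f_{\sigma'}\big)\Big],
\end{equation}
with $c_N'$ independent of $\sigma'$ and of the ensemble. The bracket is always at most $N^C$ in absolute value. So it suffices to show that, in the unweighted ensembles, it equals a common constant plus $O_\prec(N^{1-c})$.

On the support of $\xi$ we have $|\partial^kf_{\sigma'}|\le C\delta^{-1}d^{-k}$ for $k=1,2,3$. One sees this by splitting $\sigma'$ smoothly at distance $d(z)/10$ from the point $z$. By (\ref{green}), the linear term in the bracket is $O_\prec(\delta^{-4}\delta_1^{-2})$. This is small enough because $\delta_1^{-2}=N^{1-\varepsilon}$.

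For the quadratic term, cover the $\delta$-neighbourhood of $\B_{2K}$ by $O(\delta^{-2})$ discs $D_i$ with bounded overlap, of radii $d_i/100$, where $d_i$ is the value of $d$ at the centre. Let $h_i$ be a subordinate partition of unity. Let $\tilde h_i$ equal $1$ on $2D_i$ and vanish outside $3D_i$. We take their derivatives of order $k$ to be $O(d_i^{-k})$. Write
\[
Q=Q_\infty+\sum_iQ_i,\qquad Q_i(z,w)=Q(z,w)h_i(z)\tilde h_i(w).
\]
The kernel $Q_\infty$ vanishes unless $|z-w|\ge c\max(d(z),d(w))$. In each variable it is harmonic outside $\B_{3K}$ and vanishes at infinity, and
\[
|\Delta_z\Delta_wQ_\infty|\le C\delta^{-1}\delta_1^{-2}d(z)^{-2}d(w)^{-2}.
\]
Applying (\ref{green}) twice, we get $\iint Q_\infty\,d\X d\X=O_\prec(\delta^{-5}\delta_1^{-2})$.

It remains to treat $T_i=\iint Q_i\,d\X d\X$, which is a function of the points in $3D_i$. Up to a factor $C\delta^{-1}d_i^{-2}$, the functions $Q_i(z,\cdot)$ and $Q_i(\cdot,z)$ satisfy the conditions of (\ref{sing}). So for fixed $\eta>0$, off a negligible event,
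\begin{equation}\label{good}
\sup_z|\X(Q_i(z,\cdot))|+\sup_z|\X(Q_i(\cdot,z))|\le N^\eta\delta^{-1}d_i^{-2}.
\end{equation}
For two configurations we have
\[
T_i(\X)-T_i(\X')=\iint Q_i\,d(\X-\X')\,d\X+\iint Q_i\,d\X'\,d(\X-\X').
\]
Thus on the set (\ref{good}) the function $T_i$ is Lipschitz for the total variation distance between counting measures, with constant $2N^\eta\delta^{-1}d_i^{-2}$. Extend it from this set to all finite configurations in $3D_i$, with the same constant.

We now use the inequality of Pemantle and Peres \cite[Theorem 3.5]{PP}. For a determinantal process with Hermitian kernel and mean number of points $n<\infty$, and a $1$-Lipschitz function $T$, it states that
\[
\Prob(|T-\E T|\ge r)\le5\exp\Big(-\frac{r^2}{16(r+2n)}\Big).
\]
For the gas restricted to $3D_i$ we have $n\le CNd_i^2$, by (\ref{gauss}). Hence, in the gas,
\[
T_i=\hbox{const.}+O_\prec\big(\delta^{-1}d_i^{-1}\sqrt N\big)=\hbox{const.}+O_\prec\big(\delta^{-1}N^{1-\varepsilon/2}\big).
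\]
The disc $3D_i$ lies in an annulus of width less than $\delta$. By Lemma \ref{L4}, the same estimate holds for the matrix, with the same constant. Summing over $i$, the total error is $O_\prec(\delta^{-5}N^{1-\varepsilon/2})$. Since $\delta=N^{-\varepsilon^2}$ and $\varepsilon$ is small, this proves (\ref{mean}).
\end{proof}

\section{The local factor and the Fisher--Hartwig formula}
\label{s7}

Let $\sigma$ be admissible. Denote by $\sigma^{[r]}$ the charge obtained by replacing each $r_l$ in (\ref{adm}) with $\max(r_l,r)$. The potential of $\sigma-\sigma^{[r]}$ vanishes outside the discs of radius $r$ around the $z_l$. For $r=\delta_0$ only the atoms are affected, and their discs are disjoint.

\begin{lemma}\label{L6}
For the gas,
\[
\log\E_0e^{\Psi(\sigma-\sigma^{[\delta_0]})}-\tfrac12\En(\sigma-\sigma^{[\delta_0]})=\sum_{l:\,r_l=0}\Upsilon(s_l,z_l)+o(1).
\]
\end{lemma}

\begin{proof}
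Write $x=\log|z|^2$, $x'=\log|w|^2$ and $\theta=\arg(z/w)\in(-\pi,\pi]$. The correlation kernel of the gas is
\[
\mathsf K(z,w)=\frac1{\pi|zw|}\sum_ne^{i(N-n)\theta}\sqrt{p_n^0(x)p_n^0(x')}.
\]
Suppose $x$ and $x'$ are within $O(\delta_0)$ of a bulk value $x_0$, and let $\beta=NV''(x_0)$. Only labels with $\bar x_n=x_0+O(\delta_0)$ matter. By (\ref{gauss}), with relative error $O(N^{-1/2+3\varepsilon})$, we may replace $p^0_n$ by the Gaussian density of variance $1/\beta$ and mean $x_0+(N-n-NV'(x_0))/\beta$. Poisson summation then gives
\begin{align*}
\mathsf K(z,w)=\frac{\beta}{\pi|zw|}\exp\Big(&-\frac\beta8(x-x')^2-\frac\beta2\theta^2\\
&+i\theta\Big[NV'(x_0)+\frac\beta2(x+x'-2x_0)\Big]\Big)+O(N^{1/2+3\varepsilon}).
\end{align*}
For points in discs around two different atoms, $\mathsf K=O(N^{1/2+3\varepsilon})$. Indeed, either $|x-x'|>\delta_0$ and every term of the sum is smaller than any power of $N$, or the last formula applies with $|\theta|\ge cN^{-1/2+1/K}$.

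In the disc around $z_l$ use the variable $\zeta=\sqrt\beta\,(z/z_l-1)$, where $\beta=\pi N\rho(z_l)|z_l|^2$. The disc acquires the radius $R=\delta_0\sqrt{\pi N\rho(z_l)}$, which is of order $N^\varepsilon$. In these variables, after conjugation by a phase, $\mathsf K=\mathsf K_0+O(N^{-1/2+3\varepsilon})$ uniformly. Here $\mathsf K_0$ is the direct sum over the discs of the Ginibre kernels
\[
\sum_{p\ge0}\mathsf e_p(\zeta)\overline{\mathsf e_p(\zeta')},\qquad
\mathsf e_p(\zeta)=\frac{\zeta^pe^{-|\zeta|^2/2}}{\sqrt{\pi p!}}.
\]

Let $\Omega$ be the exponential of the potential of $\sigma-\sigma^{[\delta_0]}$. On the $l$-th disc it is radial, and comparable to $|\zeta/R|^{2s_l}$. We have $\E_0\prod_j\Omega(\lambda_j)=\det(1+\varsigma\mathsf K)$, where $\varsigma=\mathop{\mathrm{sgn}}(\Omega-1)$ and the operators act in $L^2(|\Omega-1|\,d^2\zeta)$. Since $s_l\ge-1+1/K$, this measure has mass $O(N^{2\varepsilon})$.

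On one disc put $h_p=1+\int(\Omega-1)|\mathsf e_p|^2d^2\zeta$. These numbers are at least $cN^{-2K\varepsilon}$. Because $\Omega$ is radial, on that disc
\[
\det(1+\varsigma\mathsf K_0)=\prod_ph_p,\qquad
(1+\varsigma\mathsf K_0)^{-1}=1-\varsigma\sum_ph_p^{-1}\,\mathsf e_p\otimes\overline{\mathsf e_p}.
\]
The last sum has a kernel bounded by $CN^{2K\varepsilon}$. Therefore the trace and the Hilbert--Schmidt norm of $(1+\varsigma\mathsf K_0)^{-1}\varsigma(\mathsf K-\mathsf K_0)$ are $O(N^{-1/2+(2K+7)\varepsilon})$. It follows that $\det(1+\varsigma\mathsf K)=(1+o(1))\det(1+\varsigma\mathsf K_0)$.

In the centring term $N\int\rho\log\Omega$ we may replace $\rho$ by $\rho(z_l)$ on each disc, with error $O(N\delta_0^3)$. The lemma now follows from formula (\ref{gin}) of the Appendix. Returning from $\zeta$ to $z$ in the energy produces the term $\frac12s_l^2\log(\pi N\rho(z_l))$.
\end{proof}

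\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Write $\mathcal F(\sigma)=\log\E e^{\Psi(\sigma)}-\frac12\En(\sigma)$ for the matrix, and $\mathcal F_0$ for the same quantity in the gas. Let $\bar\sigma$ be the average of $\sigma^{[\delta]}$ over rotations about the origin.

The density $\tau_1=\sigma^{[\delta]}-\bar\sigma$ has mean zero on every circle centred at the origin. Integrating it in the angle gives a field $\vec b$ tangent to these circles, with $\dv\vec b=\tau_1$ and $|\partial^k\vec b|\le C\delta^{-2-k}$. By rotation invariance $\E_0\Psi(\tau_1)=0$. So Lemma \ref{L5} gives
\[
\mathcal F(\sigma)=\mathcal F(\sigma-\sigma^{[\delta]}+\bar\sigma)+o(1).
\]

Next apply Lemma \ref{L4} with $\Phi=e^{\Psi(\sigma-\sigma^{[\delta]})}$. Lemma \ref{L2} supplies the moment condition and absorbs the additive error. The potential of $\sigma-\sigma^{[\delta]}$ has $L^1$ norm $O(\delta^2)$, so its mutual energy with $\bar\sigma$ is $O(\delta)$. Also $\log\Lambda$ is smooth and radial in each variable. We obtain
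\[
\mathcal F(\sigma)=\frac12\iint\log\Lambda\,d\sigma d\sigma+\frac12\sigma(\C)+\mathcal F_0(\sigma-\sigma^{[\delta]})+o(1).
\]

Now let $\tau_2=\sigma^{[\delta_0]}-\sigma^{[\delta]}$. The field $\vec b=\nabla f_{\tau_2}/4\pi$ satisfies the conditions of Lemma \ref{L5}. Hence
\[
\mathcal F_0(\sigma-\sigma^{[\delta]})=\mathcal F_0(\sigma-\sigma^{[\delta_0]})+\E_0\Psi(\tau_2)+o(1).
\]
The function $\E_0\Psi$ is radial, and its derivative in $x=\log|z|^2$ is $\sum_n\Prob_0(x_n<x)-NV'(x)$. This is $O(N^{4\eta})$ for every small $\eta$. Indeed, only $O(N^{1/2+\eta})$ of the probabilities differ appreciably from $0$ or $1$. By (\ref{gauss}) each of them is Gaussian up to $O(N^{-1/2+3\eta})$, and by symmetry the Gaussian values sum to $NV'(x)+O(1)$. Each component of $\tau_2$ has mass zero and diameter $O(\delta)$. Therefore $\E_0\Psi(\tau_2)=O(\delta N^{4\eta})=o(1)$. Together with Lemma \ref{L6}, this proves (\ref{gen}) for invertible $A$.

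For singular $A$, fix $N$ and approximate $A$ by invertible matrices; the hypotheses hold for them with $2K$ in place of $K$. Lemma \ref{L2}, applied to $p\sigma$ with $p>1$, gives uniform integrability, so (\ref{gen}) passes to the limit. Theorem \ref{T1} is the purely atomic case.
\end{proof}

\section{Multiplicative chaos and the maximum}
\label{s8}

We deduce Theorem \ref{T3} from (\ref{gen}). The truncation below is that of Berestycki \cite{Ber}; for its use with random matrices see \cite{CFLW,BDHK}. All points range over a fixed compact subset of $\mathcal R$. For large $K$ and $N$, a neighbourhood of this set lies in $\B_K$, and there $\Lambda\to\Lambda_\infty$ uniformly. Let
\[
m_N(z)=\frac{e^{s\Psi(z)}}{\E e^{s\Psi(z)}},\qquad \Psi_k(z)=\Psi(\varphi_{z,e^{-k}}),\qquad k_0\le k\le k_N,
\]
where $k_0$ is a large fixed integer and $k_N=\lfloor(\frac12-\frac1K)\log N\rfloor$. We also write $m_N$ for the measure with this density.

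Since $s^2<2$, we can choose $b\in(s,2s)$ such that $\vartheta=2s^2-(2s-b)^2<2$. Let $m_N'(z)$ equal $m_N(z)$ if $\Psi_k(z)\le2bk$ for all $k_0\le k\le k_N$, and zero otherwise. We bound indicators by exponentials and apply (\ref{gen}). First,
\begin{equation}\label{first}
\E\big[m_N(z)-m_N'(z)\big]\le\sum_k\E\big[m_N(z)e^{(b-s)(\Psi_k(z)-2bk)}\big]\le C\sum_{k\ge k_0}e^{-(b-s)^2k}.
\end{equation}
Second, if $e^{-k-1}<|z-w|\le e^{-k}$ with $k_0\le k<k_N$,
\[
\E\big[m_N'(z)m_N'(w)\big]\le\E\big[m_N(z)m_N(w)e^{(2s-b)(2bk-\Psi_k(z))}\big]\le Ce^{\vartheta k}.
\]
In the same way $\E m_N'(z)^2\le CN^{2s^2/K}e^{\vartheta k_N}$. By the Cauchy--Schwarz inequality, the pairs with $|z-w|\le e^{-k_N}$ then contribute $o(1)$ to the second moment, provided $K$ is large. For $|z-w|>e^{-k_0}$ the two-point function is bounded. So the mass of $m'_N$ is bounded in $L^2$, and for small $r$
\begin{equation}\label{second}
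\limsup_{N\to\infty}\,\E\,(m_N'\otimes m_N')\{|z-w|<r\}\le Cr^{2-\vartheta}.
\end{equation}
Since $k_0$ is arbitrary, (\ref{first}) shows that the mass of $m_N$ is uniformly integrable. By (\ref{second}), limit points of $m_N'$ have no atoms. By (\ref{first}), neither do those of $m_N$.

Consider $m_N$ jointly with the variables $\Psi(\varphi_{z,r})-\frac12$ for rational $z$ and $r>0$. Along a subsequence they converge in law to a measure $m$ and the averages of the field $\psi$. Let $H\ge0$ be a bounded continuous function of finitely many of these averages. Formula (\ref{gen}) gives the limit of their Laplace transform under the weight $m_N(z)$, and under the weight $m_N(z)m_N(w)$ for $z\ne w$. Let $h\ge0$ and $h_2\ge0$ be continuous with compact support, the support of $h_2$ avoiding the diagonal. Uniform integrability and Fatou's lemma give, respectively,
\begin{align*}
\E\big[m(h)H(\psi)\big]&=\int h(z)\,\E H\big(\psi+s\mathcal C(z,\cdot)\big)\,d^2z,\\
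\E\big[(m\otimes m)(h_2)H(\psi)\big]&\le\iint h_2(z,w)\,e^{s^2\mathcal C(z,w)}\,
\E H\big(\psi+s\mathcal C(z,\cdot)+s\mathcal C(w,\cdot)\big)\,d^2z\,d^2w.
\end{align*}
By the Cameron--Martin formula for chaos \cite{RhV,Ber}, the right-hand sides are the same expectations with $M_s$ in place of $m$. Hence $\E[m\mid\psi]=M_s$, and $\E[m\otimes m\mid\psi]\le M_s\otimes M_s$ off the diagonal. As $m$ has no atoms, $m\otimes m$ does not charge the diagonal. So the conditional variance of $m(h)$ given $\psi$ vanishes, and $m=M_s$. This proves the first statement.

Let $\mathcal M=\max_D\Psi$. The function $\Psi(w)+CN|w-z|^2$ is subharmonic in $w$. So $e^{s\Psi(z)}$ is at most $CN$ times the integral of $e^{s\Psi}$ over the disc of radius $N^{-1/2}$ around $z$. By (\ref{FH}), $\E e^{s\mathcal M}\le CN^{1+s^2/2}$. Taking $s=\sqrt2$ gives $\mathcal M\le(\sqrt2+o(1))\log N$ in probability.

For $0<s<\sqrt2$ the first statement and (\ref{FH}) give $\int_De^{s\Psi}=N^{s^2/2+o(1)}$ in probability. If $0<s'<s$, then $\int_De^{s\Psi}\le e^{(s-s')\mathcal M}\int_De^{s'\Psi}$. Therefore $\mathcal M\ge\frac12(s+s'-o(1))\log N$. Letting $s$ and $s'$ tend to $\sqrt2$ completes the proof of Theorem \ref{T3}.

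\medskip

The results above concern real exponents and points in the bulk. We have not treated complex exponents or the edges of the ring. For orthogonal $U$ the eigenvalue law is not of the form (\ref{rad}), and the method does not apply as it stands.

\appendix
\section{Appendix}

\emph{A local limit formula.} Let $c_1,\ldots,c_k\in[0,K]$ have mean $\mu$ and variance $v\ge c$. Let $\vec w$ be uniform on the unit sphere of $\C^k$. We claim that the density $p$ of $\sum c_i|w_i|^2$ satisfies, at $y=\mu+r\sqrt{v/k}$ with $|r|=O(k^{1/6})$,
\begin{equation}\label{llt}
p(y)=\sqrt{\frac k{2\pi v}}\;e^{-r^2/2}\Big(1+O\Big(\frac{1+|r|^3}{\sqrt k}\Big)\Big).
\end{equation}
Write $|w_i|^2=E_i/\sum_jE_j$ with independent standard exponential variables $E_i$. The sum $\sum_jE_j$ is independent of these ratios. Hence $p(y)$ is $k-1$ times the density at zero of $T=\sum(c_i-y)E_i$.

The cumulant generating function of $T$ is $-\sum\log(1-\theta(c_i-y))$. At $\theta=0$ its first two derivatives are $-r\sqrt{kv}$ and $(k+r^2)v$, and nearby its third derivative is $O(k)$. So it is minimal at a point $\theta=O(|r|/\sqrt k)$, with value $-r^2/2+O(|r|^3/\sqrt k)$. Under the corresponding exponential tilt, $T$ has mean zero and variance $kv(1+O(|r|/\sqrt k))$. It is again a combination of independent exponential variables with bounded coefficients, and at least $ck$ of these exceed $c$ in modulus. Its characteristic function at $\omega$ is therefore at most $(1+c\omega^2)^{-ck}$ in modulus. Fourier inversion gives the Gaussian value of its density at zero with relative error $O(k^{-1/2})$. This proves (\ref{llt}).

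\medskip

\emph{A screened singularity in the Ginibre process.} Let $\ell(|\zeta|^2)$ be the potential of $\varphi_{0,R}$. Thus $\ell(y)=\log y$ for $y\ge R^2$, and $|\ell^{(k)}(y)|\le C(R^2+y)^{-k}$ for $k\ge1$. Let $\Omega=y^se^{-s\ell(y)}$ with $y=|\zeta|^2$, and let $h_p$ be as in Section \ref{s7}. We claim that as $R\to\infty$, locally uniformly in $s>-1$,
\begin{align}\nonumber
\sum_{p\ge0}\log h_p-\frac1\pi\int\log\Omega\;d^2\zeta
={}&\frac{s^2}2\,\En(\varphi_{0,0}-\varphi_{0,R})\\ \label{gin}
&+\frac s2\log2\pi-\frac s2-\log G(1+s)+o(1).
\end{align}
Let $Y$ be a gamma variable with parameter $q=p+1+s$. Then $h_p=\frac{\Gamma(q)}{p!}\,\E e^{-s\ell(Y)}$. Taylor expansion around $Y=q$ gives
\[
\log\E e^{-s\ell(Y)}=-s\ell(q)+\frac q2\big(s^2\ell'(q)^2-s\ell''(q)\big)+O\big((R^2+q)^{-3/2}\big).
\]
Sum over $p<P$, where $P\ge R^2$. The error terms add up to $O(1/R)$. Up to $o(1)$, the asymptotics of the Barnes function, the midpoint rule and integration by parts give
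\begin{align*}
\sum\log\frac{\Gamma(q)}{p!}&=s\int_0^P\log y\,dy+\frac{s^2}2\log P+\frac s2\log2\pi-\log G(1+s),\\
\sum\ell(q)&=\int_0^P\ell(y)\,dy+\Big(s+\frac12\Big)\big(\log P-\ell(0)\big),\\
\sum q\,\ell'(q)^2&=\log P-\int\ell\,d\varphi_{0,R},\qquad
\sum q\,\ell''(q)=1-\log P+\ell(0).
\end{align*}
The multiples of $\log P$ cancel. Moreover
\[
s\int_0^P(\log y-\ell)\,dy=\frac1\pi\int\log\Omega\;d^2\zeta,\qquad
2\ell(0)-\int\ell\,d\varphi_{0,R}=\En(\varphi_{0,0}-\varphi_{0,R}).
\]
Letting $P\to\infty$ gives (\ref{gin}).

\end{document}
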